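# Optimal horizontal norm relations for unitary diagonal cycles, and Selmer groups of rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the diagonal cycles on Shimura varieties of $U(n-1,1)\times U(n,1)$, we determine all Hecke operators that satisfy an integral local horizontal norm relation, for every $n$ and every unramified place. At a split place the Hecke polynomial is optimal. At an inert place a norm relation holds for an explicit proper factor of the Hecke polynomial modulo $q+1$, and this factor is optimal. We also prove that an anticyclotomic Euler system with nonzero bottom class forces an irreducible conjugate self-dual representation to have Selmer rank one, with no large-image or ordinarity hypothesis.

## 1. Introduction

### 1.1. Setting

Let $E/F$ be a CM extension and $n\ge2$. Let $W$ be a hermitian space of dimension $n$, of signature $(n-1,1)$ at one real place of $F$ and positive definite at the others. Put $V=W\perp Ee$ with $(e,e)=1$, and
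$$\mathbf H=U(W)\subset \mathbf G=U(W)\times U(V),\qquad \mathbf C=U(1).$$
Fix a neat level $K=K_SK^S$. Here $S$ is a finite set of places containing the ramified ones, and $K^S$ is the stabilizer of a pair of self-dual lattices $(\Lambda_0,\Lambda_0\oplus O_Ee)$. Let $\xi_1$ be the image in $\mathrm{Sh}_K$ of the neutral component of the Shimura variety of $\mathbf H$. Other base cycles are obtained by conjugating $K$.

For a squarefree ideal $\mathfrak f$ prime to $S$, put
$$U_{\mathfrak f}=\{z\in\det(K\cap \mathbf H(\mathbb A_f)) : z\equiv1 \bmod \mathfrak f\}.$$
Let $\mathcal K(\mathfrak f)/E$ be the abelian extension with group $\mathbf C(\mathbb A_f)/\mathbf C(F)U_{\mathfrak f}$, via the map $z\mapsto z/\bar z$ on idèles.

For $v\notin S$, fix a place $w\mid v$ of $E$. Let $q_v$ be the residue cardinality of $v$, and $\mathcal H_v$ the spherical Hecke algebra of $\mathbf G(F_v)$ over $\mathbb Z$. Let $\mathrm{Hec}_v(X)\in\mathcal H_v[X]$ be the Hecke polynomial at $w$. Set

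- $N_v=q_v-1$ and $\mathcal R_v=\mathcal H_v[t^{\pm1}]$ if $v$ is split;
- $N_v=q_v+1$, $\mathcal R_v=\mathcal H_v$ and $t=1$ if $v$ is inert.

On cycles defined over $\mathcal K(\mathfrak f)$ with $v\nmid\mathfrak f$, the algebra $\mathcal H_v$ acts by correspondences and $t$ acts as the geometric Frobenius $\mathrm{Fr}_w$.

### 1.2. Previous results

Boumasmoud [B] constructs cycles with $\operatorname{Tr}\xi_{\mathfrak fv}=\mathrm{Hec}_v(\mathrm{Fr}_w)\xi_{\mathfrak f}$ at split places. He remarks, without proof, that his method extends to inert places. For $n=2$, inert places were treated by Jetchev [J] and split places in [BBJ]. The Hecke action in [B] is given by a formal rule, which Shah [Sh] observed need not agree with the action of correspondences.

Lai and Skinner [LS] prove the split relations for the geometric action, with coefficient systems. Cai, Fan and Lai [CFL] treat a wide class of spherical varieties, again at split places. Optimality of Euler factors is known for the Rankin–Selberg and Asai Euler systems of $\mathrm{GL}_2$, by Groutides [Gr]. I know of no proof of inert relations for general $n$, and of no optimality theorem for these cycles.

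Now let $\mathcal V$ be the associated $p$-adic Galois representation. The implication "nonzero diagonal class $\Rightarrow\dim H^1_f(E,\mathcal V)=1$" is proved in [LTXZZ] for admissible primes $p$. Using [JNS], it is proved in [LS] under three hypotheses:

1. $\mathcal V$ is absolutely irreducible.
2. Some $\sigma$ fixing $E[1](\mu_{p^\infty})$ has $\dim\mathcal V/(\sigma-1)\mathcal V=1$. Here $E[1]$ is the Hilbert class field.
3. Either an ordinarity condition holds, or some element fixing that field has no fixed vector in $\mathcal V$.

### 1.3. New results

The *norm ideal* $\mathfrak N_v\subset\mathcal R_v$ consists of the operators that send the base cycle to a trace from conductor $v$, in the local integral module of special cycles (§2.2).

Suppose $v$ is inert. For $U\in\{W,V\}$ of dimension $m$, put $r=\lfloor m/2\rfloor$. Let $T_i^U$ be the double coset of $\mathrm{diag}(\varpi1_i,1_{m-2i},\varpi^{-1}1_i)$, and put $f_U(X)=\sum_{i=0}^r(-1)^iT_i^UX^{r-i}$. Let $T^{\rm top}$ be the operator $T_r^U$ of the even-dimensional space. Define
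$$R_v=\operatorname{Resultant}(f_W,f_V),\qquad Q_v=T^{\rm top}R_v .$$
For $n=2$ this is $Q_v=T_1^W(T_1^W-T_1^V)$.

**Theorem A.** *Let $v\notin S$, of any residue characteristic.*

1. *If $v$ is split, then $\mathfrak N_v=(q_v-1,\ \mathrm{Hec}_v(t))$.*
2. *If $v$ is inert, then $\mathfrak N_v=(q_v+1,\ Q_v)$, and*
$$\mathrm{Hec}_v(1)\equiv\pm Q_vR_v \pmod{q_v+1}.$$
*In particular $\mathfrak N_v$ strictly contains $(q_v+1,\mathrm{Hec}_v(1))$.*

If the level at an inert place may change, one obtains a relation with a square root of the Euler factor (Proposition 4).

**Theorem B.** *Choose $P_v\in\mathfrak N_v$ for every $v\notin S$; for example, take $\mathrm{Hec}_v(t)$, or $Q_v$ at inert places. There are $\mathbb Z$-linear combinations of special cycles $\xi_{\mathfrak f}$, defined over $\mathcal K(\mathfrak f)$ and starting with $\xi_1$, such that*
$$\operatorname{Tr}_{\mathcal K(\mathfrak fv)/\mathcal K(\mathfrak f)}\xi_{\mathfrak fv}=P_v\,\xi_{\mathfrak f}$$
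*for all squarefree $\mathfrak fv$ prime to $S$.*

*Conversely, let $v\notin S$ be inert and $P\in\mathcal H_v$. If $P\xi_1$ is the trace from $\mathcal K(v)$ to $\mathcal K(1)$ of any algebraic cycle with integer coefficients, then $P\in(q_v+1,Q_v)$.*

The next theorem removes hypotheses 2 and 3 of §1.2. Let $p$ be any prime and $\Bbbk/\mathbb Q_p$ a finite extension with integers $\mathcal O$. Say that a $\Bbbk$-representation of $G_E$ *has weight $-1$* if it is semisimple, de Rham above $p$, and unramified and pure of weight $-1$ at almost all places. Fix a complex conjugation $\tau$ and write $\bar g=\tau g\tau$. Let $\mathcal V^\tau$ be $\mathcal V$ with $g$ acting as $\bar g$.

**Theorem C.** *Let $\mathcal V,\mathcal W$ have weight $-1$, with $\mathcal V$ absolutely irreducible and $\mathcal V^\tau\simeq\mathcal V^*(1)$. Let $\mathcal T\subset\mathcal V$ be a stable lattice. Suppose given $c_{\mathfrak f}\in H^1_f(\mathcal K(\mathfrak f),\mathcal T)$, for squarefree products $\mathfrak f$ of split places outside a finite set, with*
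$$\operatorname{cor}c_{\mathfrak fv}=P_v(\mathrm{Fr}_w)c_{\mathfrak f}.$$
*Here $P_v\in\mathcal O[X^{\pm1}]$, and $P_v(1)$ is congruent modulo $q_v-1$ to a unit times $\det(1-\mathrm{Fr}_w\mid\mathcal W)$. If $c=\operatorname{cor}_{\mathcal K(1)/E}c_1$ is not torsion, then $H^1_f(E,\mathcal V)=\Bbbk c$.*

Corollary 8 applies this to the cycles of Theorem B. Theorem C uses only split places, and it does not address the nonvanishing of $c$.

Hypothesis 2 can fail for every $p$. For example, take two elliptic curves over $F$, the first with CM by a field not contained in $E$ and the second without CM. Let $\mathcal V$ be the rational Tate module of the first tensored with the trace-zero adjoint representation of the second. It is absolutely irreducible. An element fixing $\mu_{p^\infty}$ is semisimple with eigenvalues $a^{\pm1}$ on the first factor and orthogonal on the second, so its fixed space has even dimension.

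**Sources of the methods.** The function module is taken from [LS], and the reduction of norm relations to divisibilities follows [B] and [CFL]. We compute these divisibilities with the Brauer homomorphism of Treumann and Venkatesh [TV]. An action of roots of unity is also used for split relations by Zhao [Z]. Lemma 2 is an integral form of a triangularity argument from the work of Murase and Sugano on Shintani functions.

Theorem C uses Kolyvagin primes whose Frobenius is close to the identity. This device appears, for a rank-zero statement, in work of Burungale and Sangiovanni Vincentelli [BS, §3.2]. In rank one we add a second-order reciprocity relation, analogous to the derived heights of Bertolini and Darmon, to handle the case $\mathcal V\simeq\mathcal V^\tau$.

## 2. The local problem

In §§2–4 we fix $v$, drop it from the notation, and also allow $n=1$. Write $W,V$ for the completions at $w$. Let $O$ be the ring of integers of $E_w$ and $\varpi$ a uniformizer of $F_v$.

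In the split case, a *space* is an $E_w$-vector space $U$, the set $\mathcal L(U)$ consists of all its lattices, and $G(U)=\mathrm{GL}(U)$. In the inert case, a space is a hermitian space containing a self-dual lattice, $\mathcal L(U)$ consists of the self-dual lattices, and $G(U)$ is the unitary group. Decompositions into spaces are then orthogonal.

### 2.1. Hecke operators

Let $m=\dim U$. By the Cartan decomposition, for $L,L'\in\mathcal L(U)$ there is a basis $(u_i)$ of $L$ with
$$L'=\textstyle\sum_i\varpi^{a_i}Ou_i,\qquad a_1\le\dots\le a_m. \tag{2.1}$$
In the inert case it can be taken to be a Witt basis, meaning $(u_i,u_j)=\delta_{i+j,m+1}$, and then $a_i+a_{m+1-i}=0$. Put $\operatorname{inv}(L,L')=a$.

The Hecke ring $\mathcal H(U)$ consists of kernels $P(L,L')$ that are finitely supported integer functions of $\operatorname{inv}(L,L')$, under convolution. Let $T_i$ be the indicator of $(0^{m-i},1^i)$ in the split case, and of $((-1)^i,0^{m-2i},1^i)$ in the inert case. Then $\mathcal H(U)$ is $\mathbb Z[T_1,\dots,T_{m-1},T_m^{\pm1}]$, respectively $\mathbb Z[T_1,\dots,T_{\lfloor m/2\rfloor}]$.

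We may therefore write $T_i^W$ and $T_i^V$ as the elementary symmetric functions in variables $(x_j)$ and $(x'_j)$. This identifies $\mathcal H=\mathcal H(W)\otimes\mathcal H(V)$ with the polynomials symmetric in each set, Laurent in the split case. In the inert case
$$R=\prod_{i,j}(x_i-x'_j),\qquad T^{\rm top}=\prod_i z_i,$$
where $(z_i)$ is the set of variables of the even-dimensional space.

Let $\alpha_1,\dots,\alpha_m$ be the Satake parameters for $G(U)$, base changed to $E_w$. Put $h_U(X)=\prod_i(X-q_w^{(m-1)/2}\alpha_i)$. The Hecke polynomial is $\prod(X-ab)$, where $a$ and $b$ run over the roots of $h_W$ and $h_V$.

In the split case, Tamagawa's formula reads $h_U=\sum_i(-1)^iq^{i(i-1)/2}T_iX^{m-i}$. Hence
$$\mathrm{Hec}(t)\equiv\prod_{i,j}(t-x_ix'_j)\pmod N. \tag{2.2}$$

In the inert case, the multiset $\{\alpha_i\}$ is stable under inversion and has product $1$. By [LTXZZ, Lemma B.2.6], its elementary symmetric functions satisfy
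$$q^{k(m-k)}e_k(\alpha)=\sum_i\begin{bmatrix}m-2i\\k-i\end{bmatrix}_{-q}T_i$$
for $k\le m/2$, and hence for all $k$ by symmetry. So $h_U$ has coefficients in $\mathcal H(U)$. Since $-q\equiv1$, we get
$$h_W\equiv\sum_i(-1)^iT_iX^i(X-1)^{n-2i}=(X-1)^{n-2\lfloor n/2\rfloor}\prod_j\big((X-1)^2-x_jX\big)\pmod N,$$
and likewise for $V$. If $a+a^{-1}=2+x$ and $b+b^{-1}=2+x'$, then $\prod(1-a^{\pm1}b^{\pm1})=(x-x')^2$ and $(1-a)(1-a^{-1})=-x$. Therefore
$$\mathrm{Hec}(1)\equiv\pm T^{\rm top}R^2\pmod N. \tag{2.3}$$

### 2.2. The norm ideal

Put $Y=\mathcal L(W)\times\mathcal L(V)$, $H=G(W)$, $H'=\ker(\det)$ and $C=\det H$. Let $C_0=C\cap O^\times$ and $C_1=C\cap(1+\varpi O)$, so that $C_0=\mu_N\times C_1$. For $\Lambda=h\Lambda_0\in\mathcal L(W)$, put $\Lambda^+=\Lambda\oplus Oe$ and $d(\Lambda)=\operatorname{ord}\det h$.

Let $\mathcal M$ be the group of $H'$-invariant functions $Y\to\mathbb Z$ supported on finitely many $H'$-orbits. It has commuting actions of $C=H/H'$ and $\mathcal H$:
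$$(h\phi)(y)=\phi(h^{-1}y),\qquad (P\phi)(y)=\sum_{y'}\phi(y')P(y',y).$$
In the split case let $t$ act as $\varpi\in C$. Let $\phi_0\in\mathcal M^{C_0}$ be the indicator of the $H'$-orbit $\{(\Lambda,\Lambda^+):d(\Lambda)=0\}$. Define
$$\mathfrak N=\{P\in\mathcal R:\ P\phi_0\in\operatorname{Tr}_{C_0/C_1}\mathcal M^{C_1}\}.$$
This is an ideal containing $N$.

Let $B=(\mathbb Z/N)[t^{\pm1}]$, which is $\mathbb Z/N$ in the inert case. View $P\in\mathcal R/N$ as a $B$-valued kernel, and set
$$\Phi_P(y)=\sum_{\Lambda\in\mathcal L(W)}t^{-d(\Lambda)}P\big((\Lambda,\Lambda^+),y\big)\in B. \tag{2.4}$$
Its constant term is $(P\phi_0)(y)\bmod N$, and $\Phi_P(hy)=t^{-\operatorname{ord}\det h}\Phi_P(y)$. Thus $P\phi_0$ vanishes modulo $N$ on an $H$-orbit if and only if $\Phi_P$ vanishes on it.

## 3. Three lemmas

Given $W=W_1\oplus W_2$, put $V_2=W_2\oplus E_we$. Call $y=(L,L')$ *adapted* to this decomposition if
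$$L=(L\cap W_1)\oplus(L\cap W_2),\qquad L'=(L'\cap W_1)\oplus(L'\cap V_2).$$
Call a decomposition into spaces *small* if $W_1$ is a line or, in the inert case, a plane. Call $y$ *decomposable* if it is adapted to a small decomposition.

**Lemma 1.** *A function in $\mathcal M^{C_0}$ is a trace from $\mathcal M^{C_1}$ if and only if its values at all decomposable points are divisible by $N$.*

*Proof.* Let $H_y$ be the stabilizer of $y=(L,L')$.

Suppose $y$ is adapted to a decomposition with $m=\dim W_1>0$. Apply (2.1) to $L\cap W_1$ and $L'\cap W_1$. We can then shrink $W_1$ to $\langle u_1\rangle$ in the split case and to $\langle u_1,u_m\rangle$ in the inert case. So $y$ is decomposable. The diagonal elements of $G(W_1)$ with unit entries fix $y$, and their determinants fill $C_0$. For an inert plane this is the surjectivity of $a\mapsto a/\bar a$ from $O^\times$ to $C_0$. Hence $\det H_y=C_0$.

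Conversely, suppose $h\in H_y$ has $\det h\notin C_1$. By the topological Jordan decomposition in the compact group $H_y$, we may assume that $h$ has finite order $k$ prime to $q$. The idempotent $\pi=k^{-1}\sum_{i=0}^{k-1}h^i$ preserves $L$ and $L'$, fixes $e$, and is self-adjoint in the inert case. So $y$ is adapted to $W=(1-\pi)W\oplus\pi W$, and $(1-\pi)W\ne0$.

Thus $\det H_y=C_0$ if $y$ is decomposable, and $\det H_y\subset C_1$ otherwise. Since each $\det H_y$ is open in $C$, the indicators of the $\det^{-1}(C_1)$-orbits form a basis of $\mathcal M^{C_1}$. The group $C_0/C_1$ fixes the orbits of decomposable points and permutes the others freely. The lemma follows. ∎

**Lemma 2.** *For every $n\ge0$, the map $P\mapsto\Phi_P$ is injective on $B\otimes\mathcal H(W)\otimes\mathcal H(V)$.*

*Proof.* The case $n=0$ is clear. For a basis $(u_i)$ write $u_{[i]}=u_1\wedge\dots\wedge u_i$. We first choose bases $(u_i)$ of $\Lambda_0$ and $(u'_j)$ of $\Lambda_0^+$, Witt bases in the inert case, such that
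$$u_{[i]}\wedge u'_{[n+1-i]}\quad\text{and}\quad u_{[i]}\wedge u'_{[n-i]}\wedge e\quad\text{each generate }\det\Lambda_0^+\qquad(0\le i\le n). \tag{3.1}$$
Modulo $\varpi$, these conditions define a nonempty open $\mathrm{GL}_n$-stable subset of the flag variety of $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$ over $\overline{\mathbb F}_q$. This subset contains the open $\mathrm{GL}_n$-orbit, which exists because the pair is spherical. Being unique, the open orbit is defined over $\mathbb F_q$ for both the split and the unitary form. It has a rational point by Lang's theorem. Lifting this pair of flags gives the bases.

For a possible pair of invariants $(a,b)$, let
$$y_{a,b}=(L,L')=\Big(\sum\varpi^{a_i}Ou_i,\ \sum\varpi^{b_j}Ou'_j\Big)\in Y.$$
Write $|a|_i=a_1+\dots+a_i$, and define
$$\ell(a,b)=\sum_{i=0}^n\big(2|a|_i+|b|_{n+1-i}+|b|_{n-i}-2|a|_n\big).$$
Let $\Lambda\in\mathcal L(W)$, $a'=\operatorname{inv}(\Lambda,L)$ and $b'=\operatorname{inv}(\Lambda^+,L')$. We claim that $\ell(a',b')<\ell(a,b)$ unless $\Lambda=\Lambda_0$.

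Put $\alpha_i=|a|_i-|a'|_i$ and $\beta_j=|b|_j-|b'|_j$. Then
$$\varpi^{\alpha_i}u_{[i]}\in\textstyle\bigwedge^i\Lambda,\qquad \varpi^{\beta_j}u'_{[j]}\in\bigwedge^j\Lambda^+,\qquad \alpha_n=\beta_{n+1}=d(\Lambda).$$
By (3.1),
$$\alpha_i+\beta_{n+1-i}\ge\alpha_n,\qquad \alpha_i+\beta_{n-i}\ge\alpha_n\qquad(0\le i\le n).$$
Summing gives $\ell(a,b)\ge\ell(a',b')$.

If equality holds, all $\beta_j$ equal $\beta_0=0$. Then $d(\Lambda)=0$ and all $\alpha_i$ vanish. For $1\le i\le n$, use a generator of $\det\Lambda^+=\det\Lambda_0^+$ to view $u'_{[n+2-i]}$ as an integral $(i-1)$-form on both lattices. Contracting it with $u_{[i]}$ gives a vector of $\Lambda\cap\sum_{k\le i}Ou_k$. Its $u_i$-coefficient is a unit by (3.1). So $\Lambda_0\subset\Lambda$, and $\Lambda=\Lambda_0$. This proves the claim.

Given $P\neq0$, choose $(a,b)$ in its support with $\ell(a,b)$ minimal. Only $\Lambda_0$ contributes to $\Phi_P(y_{a,b})$, which is therefore nonzero. ∎

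**Lemma 3.** *Fix a small decomposition and let $P\in\mathcal R/N$. Then $\Phi_P$ vanishes at all adapted points if and only if $P$ is killed by the following substitution:*

- *$x_1\mapsto t/x'_1$, in the split case;*
- *$z_1\mapsto0$, in the inert case with $\dim W_1=1$;*
- *$x_1\mapsto x'_1$, in the inert case with $\dim W_1=2$.*

*Proof.* Let $\mu_N$ act by scalars on $W_1$ and trivially on $V_2$. For $\zeta\in\mu_N\setminus\{1\}$, the element $\zeta-1$ is a unit. So a lattice in $W$ or $V$ either decomposes along the two summands and is fixed by $\mu_N$, or has trivial stabilizer. Modulo $N$, a finite sum of a $\mu_N$-invariant function over lattices may thus be restricted to decomposed lattices.

Apply this first to convolution. It shows that restriction of kernels to decomposed lattices is a ring homomorphism
$$\mathcal H(W)\to\mathcal H(W_1)\otimes\mathcal H(W_2)/N,\qquad T_k\mapsto\sum_{i+j=k}T_i\otimes T_j, \tag{3.2}$$
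and likewise for $V=W_1\oplus V_2$.

For $a\in\mathcal H(W_1)$, put $a^*(L,\Lambda)=t^{d(L)-d(\Lambda)}a(\Lambda,L)$. This ring homomorphism is the identity in the inert case. In the split case it sends $T_1$ to $tT_1^{-1}$. Compose the two maps (3.2) with $a\otimes b\mapsto a^*b$ on the two copies of $\mathcal H(W_1)$. We obtain a $B$-algebra homomorphism
$$\mathrm{br}:\mathcal R/N\to\mathcal H(W_1)\otimes\big(B\otimes\mathcal H(W_2)\otimes\mathcal H(V_2)\big).$$
By (3.2), it is the substitution in the statement. For an inert line, note that $\mathcal H(W_1)=\mathbb Z$ and only the even-dimensional space loses a variable.

Now apply the same restriction to the sum (2.4), at an adapted point $y=(L_1\oplus L_2,L'_1\oplus L'_2)$. Normalize $d$ on the two summands so that it is additive. Summing first over lattices in $W_1$ gives
$$\Phi_P(y)=t^{-d(L_1)}\,\Phi_{\mathrm{br}(P)(L_1,L_1')}(L_2,L'_2),$$
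where the right side is formed for $W_2\subset V_2$. By Lemma 2, this vanishes for all adapted $y$ exactly when $\mathrm{br}(P)=0$. ∎

## 4. Proof of Theorem A

We may assume $N>1$. By Lemmas 1 and 3, $\mathfrak N/(N)$ is the intersection of the kernels of the substitutions in Lemma 3. By symmetry, $P$ lies in it if and only if, in the full (Laurent) polynomial ring over $B$, it is divisible by

- every $t-x_ix'_j$, in the split case;
- every $z_i$ and every $x_i-x'_j$, in the inert case.

The quotient by any one of these factors is again a (Laurent) polynomial ring over $\mathbb Z/N$. Each other factor has a coefficient $\pm1$ there, so it is not a zero divisor. By induction, divisibility by every factor is equivalent to divisibility by their product. The product is symmetric and is not a zero divisor, so the quotient is symmetric too.

The product is $\mathrm{Hec}(t)$ in the split case, by (2.2), and $Q$ in the inert case. The congruence in part 2 is (2.3). For $n\geq2$ the containment is strict, because $Q$ is not a zero divisor and $R$ is not a unit modulo $N$. ∎

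### A square root of the Euler factor

Let $v$ be inert and let $U$ be the even-dimensional member of $\{W,V\}$. Call a lattice $L\subset U$ *modular* if $L=\varpi L^\vee$. Define $Y^\bullet$ and $\mathcal M^\bullet$ as in §2.2, with modular lattices in $U$. Inclusion of a modular lattice in a self-dual one defines a correspondence $I:\mathcal M\to\mathcal M^\bullet$, with transpose $I^\vee$.

**Proposition 4.** *The function $IP\phi_0$ is a trace from $(\mathcal M^\bullet)^{C_1}$ if and only if $P\in(N,R)$. Moreover, $(IR)^\vee(IR)\equiv\pm\mathrm{Hec}(1)\pmod N$.*

For $n=1$ we have $R=1$, and this is the local form of the Heegner point relation $\operatorname{Tr}x_\ell=T_\ell x$.

*Proof.* The kernel $I^\vee I(L,L')$ counts modular lattices in $L\cap L'$. It vanishes unless $(L,L')$ has the invariant of some $T_i$. If $2i=\dim U$, the only such lattice is $L\cap L'$. If $2i<\dim U$, then $L$ and $L'$ share a vector of norm one. The group $\mu_N$, acting on its line, permutes the modular lattices freely, since this line has no modular lattice. Hence $I^\vee I\equiv T^{\rm top}\pmod N$. With (2.3), this proves the last assertion.

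If $IP\phi_0$ is a trace, then so is $T^{\rm top}P\phi_0$. Theorem A and cancellation of $T^{\rm top}$ give $P\in(N,R)$.

For the converse, the proof of Lemma 1 applies to $Y^\bullet$. The Cartan decomposition for unitary similitudes gives (2.1) with $a_i+a_{m+1-i}=1$. So $m$ is even, and each decomposable point $y^\bullet$ is adapted to a decomposition with $W_1$ a plane. Using $\mu_N$ on this plane, $(IP\phi_0)(y^\bullet)$ is congruent to a sum of values of $P\phi_0$ at adapted points. These vanish modulo $N$ for $P\in(N,R)$, by Lemma 3. ∎

## 5. Proof of Theorem B

Let $\mathcal Y\subset\mathcal X$ be the symmetric domains of $\mathbf H\subset\mathbf G$. Let $\mathbf Z$ be the centre of $\mathbf G$, and $\mathbf H'=SU(W)$. Let $\mathfrak z_g$ be the image of $\mathcal Y\times gK$ in $\mathrm{Sh}_K$. We use three standard facts [B, §§3.1, 3.4].

- The stabilizer of $\mathcal Y$ in $\mathbf G(F)$ is $\mathbf Z(F)\mathbf H(F)$, and $\mathfrak z_g=\mathfrak z_{g'}$ exactly when $g'\in\mathbf Z(F)\mathbf H(F)gK$.
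- The groups $\mathbf H'(F)$ and $\mathbf H'(\mathbb A_f)$ have the same orbits on $\mathbf G(\mathbb A_f)/K$, by strong approximation.
- For $h\in\mathbf H(\mathbb A_f)$, the Galois element attached to $\det h$ sends $\mathfrak z_g$ to $\mathfrak z_{hg}$.

Neatness gives one more fact.

$(*)$ *Let $z\in\mathbf Z(F)$ and $h\in\mathbf H(\mathbb A_f)$ with $\det h\in\mathbf C(F)$. If $zh$ lies in a conjugate of $K$, then $z=1$ and $\det h=1$.*

Indeed, write $z=(z_W,z_V)$. At every finite place, $z_V$ is an eigenvalue of $zh$ on $W\oplus V$, the element $z_V/z_W$ is a ratio of eigenvalues, and $z_W^n\det h$ is a product of eigenvalues. These three elements of $E$ are therefore units of relative norm one. So they are roots of unity, and they are trivial by neatness.

Consider the $\mathbf H'(\mathbb A_f)$-invariant integer functions on $\mathbf G(\mathbb A_f)/K$ supported on finitely many orbits. Define $\mathrm{cyc}$ by sending the indicator of the orbit of $gK$ to $\mathfrak z_g$. This map is Galois equivariant. By $(*)$, the stabilizer of $\mathcal Y\times gK$ in $\mathbf G(F)$ lies in $\mathbf H'(F)$. Hence the pullback of $\mathrm{cyc}(\phi)$ to the covering $\mathcal X\times\mathbf G(\mathbb A_f)/K$ is
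$$\sum_{\gamma\in\mathbf G(F)/\mathbf H'(F)}\ \sum_{gK}\phi(gK)\,\gamma(\mathcal Y\times gK).$$
Hecke correspondences act on this covering through the second factor. So $\mathrm{cyc}$ is equivariant for the geometric Hecke action.

Choose $\phi_{1,v}\in\mathcal M_v^{C_1}$ with trace $P_v\phi_{0,v}$. Let $\phi_S$ be the indicator of $\mathbf H'(F_S)K_S$, and set
$$\xi_{\mathfrak f}=\mathrm{cyc}\Big(\phi_S\otimes\bigotimes_{v\mid\mathfrak f}\phi_{1,v}\otimes\bigotimes_{v\notin S,\ v\nmid\mathfrak f}\phi_{0,v}\Big).$$
This cycle is fixed by $U_{\mathfrak f}$. By $(*)$ we have $\mathbf C(F)\cap U_1=1$, so $\operatorname{Gal}(\mathcal K(\mathfrak fv)/\mathcal K(\mathfrak f))$ is the group $C_0/C_1$ at $v$. The norm relations follow.

For the converse, let $v$ be inert. Suppose $g,g'\in\mathbf G(F_v)$ satisfy $\mathfrak z_g=\mathfrak z_{g'}$, so that $g'K=z\gamma gK$ with $z\in\mathbf Z(F)$ and $\gamma\in\mathbf H(F)$. Away from $v$ we have $z\gamma\in K^v$. Since $\mathbf C(F_v)=C_0$, we have $z\in K_v$, and we can replace $\gamma_v$ by an element of $\mathbf H(F_v)\cap K_v$ with the same determinant. Now $(*)$ gives $z=1$ and $\det\gamma=1$.

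Thus distinct $H'$-orbits in $Y$ give distinct cycles, and the multiplicity of $\mathfrak z_g$ in $P\xi_1$ is $(P\phi_0)(gK_v)$. If $gK_v$ is decomposable, then $C_0$ fixes $\mathfrak z_g$, so its multiplicity in any trace is divisible by $N_v$. Lemma 1 and Theorem A finish the proof. ∎

**Remark.** For $y=(L,L')$, send $1_{H'y}$ to $[H'_L:H'_y]\,[y]\in\mathbb Z[H'\backslash Y]$. Over $\mathbb Q$ this is the inverse of averaging over $H'$, so it is equivariant for the formal Hecke action of [B]. It sends $\phi_0$ to the base point. The relations of Theorem B therefore also hold, over $\mathbb Z$, in the formulation of [B].

## 6. Proof of Theorem C

### 6.1. Preliminaries

Replace $\mathcal W$ by $\mathcal W\oplus\mathcal W^\tau\oplus\mathcal V\oplus\mathcal V^\tau$. Fix a stable lattice in it having $\mathcal T\oplus\mathcal T^\tau$ as a summand. Put $\Delta(g)=\det(1-g\mid\mathcal W)$. Then $\Delta(\bar g)=\Delta(g)$, and $\Delta(\mathrm{Fr}_w^{\pm1})\in(P_v(1),q_v-1)$.

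Choose a finite set $\Sigma\supset S$ containing the places above $p$ and all exceptional places in the hypotheses. Enlarge it so that $\mathbf C(\mathbb A_f)=\mathbf C(F)\mathbf C(F_\Sigma)U_1$. Let $E_M$ be obtained from $E$ by adjoining all $p^M$-th roots of all $\Sigma$-units, and put $E_\infty=\bigcup E_M$. Let $G'\subset G_{E_\infty}$ be the subgroup acting trivially on $\mathcal W$. It is normal in $G_F$.

Say that a split place $v\notin\Sigma$ is *$M$-close* to $g\in G_{E_\infty}$ if an arithmetic Frobenius above $v$ agrees with $g$ on $E_M$ and on the lattice modulo $p^M$. Chebotarev's theorem supplies infinitely many such places. They satisfy $q_v\equiv1\bmod p^M$. If $p^M\nmid\Delta(g)$, it follows that
$$P_v(1)\mid\Delta(g). \tag{6.1}$$

For such $v$, the group $\mathbf C(\mathbb A_f)/\mathbf C(F)\mathbf C(F_\Sigma)U_v$ is the quotient of $\mathbb F_{q_v}^\times$ by a group of $\Sigma$-units. These are $p^M$-th powers modulo $w$. So there is a character
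$$\chi_v:\operatorname{Gal}(\mathcal K(v)/E)\to\mathbb Z/p^M$$
that is surjective on inertia at $w$ and trivial on all decomposition groups above $\Sigma$. It satisfies $\chi_v(\bar g)=-\chi_v(g)$.

Let $\eta$ be a character of $\operatorname{Gal}(\mathcal K(\mathfrak f)/E)$ with values in the units of a finite $\mathcal O$-algebra $\Omega$. Put
$$c_{\mathfrak f}(\eta)=\operatorname{cor}_{\mathcal K(\mathfrak f)/E}(c_{\mathfrak f}\otimes1)\in H^1(E,\mathcal T\otimes\Omega(\eta)).$$
These classes are functorial in $\Omega$ and unramified outside $\Sigma$ and $\mathfrak f$. They satisfy
$$c_{\mathfrak fv}(\eta)=P_v(\eta(\mathrm{Fr}_w)^{-1})\,c_{\mathfrak f}(\eta). \tag{6.2}$$
If $\eta$ is locally trivial above $\Sigma$, the localizations of $c_{\mathfrak f}(\eta)$ there come from $H^1_f(E_w,\mathcal T)\otimes\Omega$. To see this, corestrict first to the field cut out by $\eta$, in which these places split completely.

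**Lemma 5.** *There is $\gamma\in G_{E_\infty}$ such that $\gamma^{p^k}\to1$ and $\log\gamma$ is invertible on $\mathcal W$. Moreover, restriction $H^1(E,\mathcal V)\to\operatorname{Hom}_{G_E}(G',\mathcal V)$ is injective.*

*Proof.* Let $J$ be the image of $G_E$ on the $\mathbb Q_p$-space $\mathcal W\oplus\mathbb Q_p(1)$. This representation is Hodge–Tate, so $J$ is open in its Zariski closure [Bo].

By an argument of Deligne, the closure contains the elements $\omega(a)=(a,a^2)$. Indeed, purity implies that every multiplicative relation among the eigenvalues of a Frobenius also holds for the corresponding entries of $\omega(a)$. So $\omega(a)$ lies in the algebraic group generated by the semisimple part of that Frobenius. Hence $J$ contains a central element $\omega(a)$ of infinite order.

By [Se], $\operatorname{Lie}J\otimes\mathbb C_p$ contains a Hodge–Tate operator $\vartheta$, with integer eigenvalues, acting by $1$ on $\mathbb Q_p(1)$. The element $2\vartheta-d\omega$ kills $\mathbb Q_p(1)$ and has odd eigenvalues on $\mathcal W$. Let $J_0$ be the image of $G_{E(\mu_{p^\infty})}$. We have shown that the determinant on $\mathcal W$ is a nonzero polynomial on $\operatorname{Lie}J_0$.

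By Kummer theory, the quotient of $J_0$ by the image of $G_{E_\infty}$ is a subquotient of some $\mathbb Z_p(1)^j$. The element $\omega(a)$ acts on it both trivially and by $a^2$, so it is finite. Exponentiate a small invertible element of $\operatorname{Lie}J_0$, lift it to $G_{E_\infty}$, and take the pro-$p$ part of the lift. This gives $\gamma$.

Finally, $H^1(J,\mathcal V)=0$ because the central element $\omega(a)$ acts by $a\ne1$. On the kernel of $G_E/G'\to J$ it acts by $a^2$, so this kernel has no nonzero equivariant map to $\mathcal V$. Inflation–restriction gives the injectivity. ∎

Put $D=\Delta(\gamma)\ne0$, and fix a basis of $\mathbb Z_p(1)$. Choose a perfect bilinear form on $\mathcal V$, integral on $\mathcal T$, with
$$[gx,\bar gy]=\chi_{\rm cyc}(g)[x,y].$$
By Schur's lemma, $[y,x]=\varepsilon[x,y]$ with $\varepsilon=\pm1$.

Let $b\in H^1_f(E,\mathcal T)$ be arbitrary, and fix cocycles representing $b$ and $c$. Put $\mathcal T^*=\operatorname{Hom}(\mathcal T,\mathcal O(1))$. The formula
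$$\langle s(g),x\rangle=[x,b(\bar g)]$$
defines a cocycle $s$ with class in $H^1_f(E,\mathcal T^*)$.

### 6.2. Deforming both classes

Write $\mathcal O_M[\epsilon]=(\mathcal O/p^M)[\epsilon]/(\epsilon^2)$.

**Lemma 6.** *Suppose $p^M\nmid D$. There are distinct places $v_1,\dots,v_r$, all $M$-close to $\gamma$, with the following property. Put*
$$\Sigma'=\Sigma\cup\{v_i\},\quad\chi=\chi_{v_1}-\chi_{v_2},\quad A=\mathcal T\otimes\mathcal O_M[\epsilon](1+\epsilon\chi),\quad A^*=\mathcal T^*\otimes\mathcal O_M[\epsilon](1-\epsilon\chi).$$
*Then there is an $A^*$-valued cocycle $\tilde s=Ds+\epsilon s'$, unramified outside $\Sigma'$, such that $s'$ is locally a coboundary above $\Sigma$.*

*Proof.* Take any $r$ such places, and let $G_{\Sigma'}$ be the Galois group of the maximal extension of $E$ unramified outside $\Sigma'$. For $a\in\mathbb Z^r$, put $\chi_a=\sum a_i\chi_{v_i}$. The cocycle condition for $\chi_a$ is $ds'=\chi_a\cup Ds$.

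The class $\chi_a\cup Ds\in H^2(G_{\Sigma'},\mathcal T^*/p^M)$ is locally trivial above $\Sigma$, because $\chi_a$ is. It is locally trivial above each $v_i$, because $D$ kills the unramified $H^1$ there.

By Poitou–Tate duality [NSW, (8.6.7)], the group of locally trivial classes in this $H^2$ is dual to the group of locally trivial classes in $H^1(G_{\Sigma'},\mathcal T/p^M)$. The latter is contained in $H^1(G_\Sigma,\mathcal T/p^M)$. So the $a$ for which $s'$ exists, with the required local property, form a subgroup of $\mathbb Z^r$ of index at most
$$\#H^1(G_\Sigma,\mathcal T/p^M)\cdot\prod_{w\mid\Sigma}\#H^1(E_w,\mathcal T^*/p^M).$$
This bound is independent of $r$. For larger $r$, the subgroup contains a difference of two standard basis vectors. Renumber the places accordingly. ∎

By (6.1) and (6.2), a scalar multiple of $c_{v_1v_2}(1+\epsilon\chi)$ is represented by an $A$-valued cocycle
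$$\tilde c=D^2c+\epsilon c'.$$

### 6.3. The reciprocity estimate

For $g\in G_{E_\infty}$ with $\Delta(g)\neq0$, put
$$\Theta_1(g)=\langle s(g),(g-1)^{-1}c(g)\rangle,\qquad \Theta_2(g)=\langle s(g),g(g-1)^{-2}c(g)\rangle.$$

**Proposition 7.** *Let $\nu\ge0$ be such that $p^\nu(g-1)^{-1}$ and $p^\nu(\bar g-1)^{-1}$ preserve $\mathcal T$. Then*
$$D^7\big(\Theta_1(g)+\Theta_1(\bar g)\big)\in\mathcal O,\qquad D^7\big(\Theta_2(g)-\Theta_2(\bar g)\big)\in p^{-\nu}\mathcal O .$$

*Proof.* Choose $m$ with $\Delta(g)^2\mid p^m$. Then choose $M>m+2\nu$ with $p^M\nmid D$, and take $\chi,\tilde s,\tilde c$ as in §6.2. Multiplying $g$ by an inertia element above $v_1$ changes nothing in the statement. So we may assume $\chi(g)=1$ and $\chi(\bar g)=-1$.

*The prime.* Take a finite Galois extension of $F$ containing $E_M$, through which the lattice modulo $p^M$, $\chi$, $\tilde c$ and $\tilde s$ all factor. Choose a split place $v\notin\Sigma'$ with an arithmetic Frobenius $\varphi$ that agrees with $g$ on this extension. Let $\sigma$ be an inertia element at the same place, whose $p$-adic tame character is the fixed basis of $\mathbb Z_p(1)$. Scale $\psi=\chi_v$ so that $\psi(\sigma)=1$.

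At the conjugate place, $\bar\varphi$ is a Frobenius. Since $\tau$ inverts roots of unity, $\bar\sigma^{-1}$ has the same tame character as $\sigma$. Also $\psi(\bar\sigma^{-1})=1$.

*The derivative class.* Let $\delta$ be a second variable with $\delta^2=0$, and put $\eta=(1+\epsilon\chi)(1+\delta\psi)$. By (6.2), the class $c_{v_1v_2v}(\eta)$ reduces modulo $\delta$ to $(a+\epsilon a')\,c_{v_1v_2}(1+\epsilon\chi)$, where $a=P_v(1)$. By (6.1), the element $(a+\epsilon a')(a-\epsilon a')=a^2$ divides $p^m$. So a multiple of $c_{v_1v_2v}(\eta)$ is represented by a cocycle $p^m\tilde c+\delta\kappa$. The $A$-valued cochain $\kappa$ satisfies
$$\kappa(g_1g_2)=\kappa(g_1)+g_1\kappa(g_2)+p^m\psi(g_1)\,g_1\tilde c(g_2). \tag{6.3}$$
Thus $\kappa\bmod p^m$ is a cocycle, unramified outside $\Sigma'\cup\{v\}$.

On inertia above $v$, the cochain $\kappa$ is a homomorphism. As $q_v\equiv1\bmod p^M$, it takes the same value at $\sigma$ and at $\varphi\sigma\varphi^{-1}$. Apply (6.3) to $\varphi\cdot\sigma=(\varphi\sigma\varphi^{-1})\cdot\varphi$, and argue likewise at the conjugate place. This gives, in $A$,
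$$(\varphi-1)\kappa(\sigma)=p^m\tilde c(\varphi),\qquad(\bar\varphi-1)\kappa(\bar\sigma^{-1})=p^m\tilde c(\bar\varphi). \tag{6.4}$$

*Reciprocity.* The local invariants of $\tilde s\cup\kappa$, taken modulo $p^m$, sum to zero. They are as follows.

- Outside $\Sigma'\cup\{v\}$ they vanish, since both classes are unramified.
- Above $\Sigma$ they vanish by Lemma 6, the property stated after (6.2), and the orthogonality of the local groups $H^1_f$ [BK, Proposition 3.8].
- Above $v_i$ they are killed by $D^4$. Indeed, $A/p^m$ is an extension of $\mathcal T/p^m$ by itself, and $D$ kills both the unramified part and the singular quotient of the local $H^1$ of $\mathcal T/p^m$.
- Above $v$, the class $\tilde s$ is unramified. By the formula for the tame local pairing, the two invariants are $\langle\tilde s(\varphi),\kappa(\sigma)\rangle$ and $\langle\tilde s(\bar\varphi),\kappa(\bar\sigma^{-1})\rangle$, up to a common sign.

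Hence
$$D^4\Big(\langle\tilde s(g),\kappa(\sigma)\rangle+\langle\tilde s(\bar g),\kappa(\bar\sigma^{-1})\rangle\Big)\equiv0\pmod{p^m}. \tag{6.5}$$

Lift the values of $c'$, $s'$ and $\kappa$ to characteristic zero. On $A$, the element $\varphi$ acts as $(1+\epsilon)g$, and
$$\big((1+\epsilon)g-1\big)^{-1}=(g-1)^{-1}-\epsilon\,g(g-1)^{-2}.$$
Since $M>m+2\nu$, equation (6.4) gives
$$p^{-m}\kappa(\sigma)\equiv\big((g-1)^{-1}-\epsilon\,g(g-1)^{-2}\big)\big(D^2c(g)+\epsilon c'(g)\big)\pmod{\mathcal T[\epsilon]}.$$
The same formula holds for $\kappa(\bar\sigma^{-1})$ and $\bar g$, with the sign of the double pole reversed.

Substitute into (6.5) and divide by $p^m$. The constant term gives the first assertion. In the coefficient of $\epsilon$, every term involving $c'$ or $s'$ has only a simple pole, so it lies in $p^{-\nu}\mathcal O$. This gives the second assertion. ∎

### 6.4. Conclusion

Let $X$ and $\bar X$ be the logarithms of $\gamma$ and $\bar\gamma$ on $\mathcal V$. Both are invertible. For $u\in G'$, apply Proposition 7 to $g=u\gamma^{p^k}$, with $\nu=k+O(1)$. As $k\to\infty$ we have $g\to u$ and $p^k(g-1)^{-1}\to X^{-1}$. Multiply the two estimates by $p^k$ and $p^{2k}$ and pass to the limit:
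$$\langle s(u),X^{-j}c(u)\rangle=(-1)^j\langle s(\bar u),\bar X^{-j}c(\bar u)\rangle\qquad(j=1,2).$$
Since $[\bar Xx,y]=-[x,Xy]$, this says
$$[X^{-j}c(u),b(\bar u)]=\varepsilon\,[X^{-j}b(u),c(\bar u)]\qquad(u\in G',\ j=1,2). \tag{6.6}$$

Suppose $b$ and $c$ are linearly independent. By Lemma 5, they remain so in $\mathsf H=\operatorname{Hom}_{G_E}(G',\mathcal V)$. We use two elementary facts. By Schur's lemma, independent equivariant maps from $G'$ to absolutely irreducible representations have joint image spanning the direct sum of their targets. Also, a quadratic form that vanishes on a spanning subgroup vanishes identically.

*Case $\mathcal V\not\simeq\mathcal V^\tau$.* The values $(c(u),b(u),c(\bar u),b(\bar u))$ span $\mathcal V^2\oplus(\mathcal V^\tau)^2$. So (6.6) holds for four arbitrary vectors. This contradicts the nondegeneracy of $[X^{-1}x,y]$.

*Case $\mathcal V\simeq\mathcal V^\tau$.* Choose an isomorphism $\iota:\mathcal V^\tau\to\mathcal V$, and put $f^\dagger(u)=\iota f(\bar u)$ for $f\in\mathsf H$. The form $(x,y)=[x,\iota^{-1}y]$ is symmetric or alternating by Schur's lemma, and $X$ is skew-adjoint for it. So one of the nondegenerate forms $(X^{-1}x,y)$ and $(X^{-2}x,y)$ is symmetric, and the other is alternating. Write
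$$c\otimes b^\dagger-\varepsilon\,b\otimes c^\dagger=\sum_{k,l}\lambda_{kl}\,f_k\otimes f_l$$
with the $f_k\in\mathsf H$ linearly independent. Then (6.6) gives
$$\sum_{k,l}\lambda_{kl}(X^{-j}x_k,x_l)=0\qquad\text{for all }x_k\in\mathcal V\text{ and }j=1,2.$$
The symmetric form forces $\lambda_{kl}=-\lambda_{lk}$, and the alternating form forces $\lambda_{kl}=\lambda_{lk}$. Thus $c\otimes b^\dagger=\varepsilon\,b\otimes c^\dagger$, which contradicts the independence of $b$ and $c$.

So $b\in\Bbbk c$, and Theorem C is proved. ∎

### 6.5. Application to diagonal cycles

Assume $F\ne\mathbb Q$, so that $\mathrm{Sh}_K$ is projective. Let $\Pi_n,\Pi_{n+1}$ be regular algebraic, conjugate self-dual, cuspidal representations of $\mathrm{GL}_n,\mathrm{GL}_{n+1}$ over $E$, unramified outside $S$. Take $\Bbbk$ large enough, and put $\mathcal V_\Pi=(\rho_{\Pi_n}\otimes\rho_{\Pi_{n+1}})(n)$. Let $\theta$ be their system of Hecke eigenvalues at split places outside $S$ and $p$.

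Let $\mathcal V$ be an absolutely irreducible, conjugate self-dual summand of $\mathcal V_\Pi$ or $\mathcal V_\Pi^\tau$. Suppose given the data that define the diagonal class:

- a Hecke operator $T_0$, at the same places, killing $H^{2n}(\mathrm{Sh}_{K,\bar E},\mathcal O)$ and satisfying $\theta(T_0)\neq0$;
- a $G_E$-equivariant map $\pi:H^{2n-1}(\mathrm{Sh}_{K,\bar E},\Bbbk(n))\to\mathcal V$ with $\pi\circ T=\theta(T)\pi$ for all such Hecke operators $T$.

Let $\mathrm{AJ}$ be the étale Abel–Jacobi map.

**Corollary 8.** *For every prime $p$, if $\pi\,\mathrm{AJ}(T_0\operatorname{Tr}_{\mathcal K(1)/E}\xi_1)\ne0$, then $\dim H^1_f(E,\mathcal V)=1$.*

*Proof.* Apply Theorem B with $P_v=\mathrm{Hec}_v(t)$. Put $c_{\mathfrak f}=\pi\,\mathrm{AJ}(T_0\xi_{\mathfrak f})$, with values in the image $\mathcal T$ of integral cohomology. These classes satisfy the norm relations for the polynomials $\theta(\mathrm{Hec}_v)$. By unramified local-global compatibility,
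$$\theta(\mathrm{Hec}_v)(1)\equiv\det(1-\mathrm{Fr}_w\mid\mathcal V_\Pi)\pmod{q_v-1}.$$
The representation $\mathcal V_\Pi$ is de Rham, and it is pure of weight $-1$ at every finite place [Ca]. Hence the local $H^1$ of $\mathcal V$ vanishes away from $p$, and $H^1_g=H^1_f$ above $p$. Abel–Jacobi classes lie in $H^1_g$ above $p$ [NN, Theorem B]. So every $c_{\mathfrak f}$ lies in $H^1_f$, and Theorem C applies with $\mathcal W=\mathcal V_\Pi$. ∎
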